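# Noether–Lefschetz loci of surfaces in $\mathbb P^3$: enumeration in degree five, existence in every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Noether–Lefschetz locus of surfaces of degree $d$ in $\mathbb P^3$ splits into pieces indexed by a discriminant. For quintics we show that the virtual degrees of all the pieces are the Fourier coefficients of one modular form of weight 26, which we determine. For every $d\ge5$ we show that each admissible rank two lattice of discriminant at least $d^2(d^2-1)/12$ is the Picard lattice of a smooth surface, and arises from a reduced component of maximal codimension. For such components the bound is asymptotically sharp.

## 1. Introduction

By the Noether–Lefschetz theorem, the plane section $H$ generates the Picard group of a very general surface of degree $d\ge4$ in $\mathbb P^3$. The smooth surfaces for which it does not form a countable union $NL_d$ of subvarieties of $|\mathcal O_{\mathbb P^3}(d)|$. Each component has codimension at most $p_g=\binom{d-1}3$, and is called *general* if equality holds.

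Cukierman, Lopez and Vainsencher [CLV] ask for the degree of the locus $NL(W,d)$ of surfaces containing a curve of a given family $W$. They compute it for elliptic quartics. Lines, conics and twisted cubics are treated in [MSVX]. Each family needs its own compactification. For $d=4$, Maulik and Pandharipande [MP] handle all families at once by means of a modular form. Our first aim is to do the same for $d=5$.

To a class $D$ on a surface of degree $d$ we attach
$$e=D\cdot H,\qquad s=D^2,\qquad m=e^2-ds ,$$
and call $m$ the *discriminant*. It is unchanged under $D\mapsto\pm D+tH$. Adjunction gives $s\equiv de \pmod 2$, and such pairs $(e,s)$ are called *admissible*.

For quintics we may take $e\in\{0,1,2\}$. Let $N_e(m)$ be the virtual number of pairs $(X,D)$ with these invariants, where $X$ runs over a general $\mathbb P^4$ of quintics. The definition is in 3.2. Put $\Theta_e=\sum_m N_e(m)q^{m/10}$.

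**1.1. Theorem.** *The vector $\Theta=(\Theta_0,\Theta_1,\Theta_2)$ is a modular form of weight $26$, given in closed form by (6.1). It begins*
$$\begin{aligned}
\Theta_0&=1-175\,q+15030\,q^2+2431060\,q^3+15674918900\,q^4+\cdots\\
\Theta_1&=1275\,q^{8/5}-230775\,q^{13/5}+873187750\,q^{18/5}+583463480500\,q^{23/5}+\cdots\\
\Theta_2&=-187850\,q^{12/5}+143163750\,q^{17/5}+187999244100\,q^{22/5}+\cdots
\end{aligned}$$

A general component of $NL_5$ contributes its degree, with multiplicity, for each class of the given type that it carries. By Voisin [Vo], the only other components are those of lines and conics. These, and loci of singular quintics, contribute correction terms. We do not give a closed formula for the corrections. In 6.2 we carry out the separation for $m=36$, and recover the number found in [CLV].

Our second aim is to decide, in every degree, which invariants belong to a general component.

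**1.2. Theorem.** *Let $d\ge5$ and let $(e,s)$ be admissible. Let $r$ be the distance from $e-d(d-3)/2$ to the nearest multiple of $d$. Suppose that*
$$e^2-ds\ \ge\ \frac{d^2(d^2-1)}{12}-2d-r(d-r).$$
*Then $NL_d$ has a generically reduced general component whose very general member has Picard group $\mathbb ZH\oplus\mathbb ZD$, with $D\cdot H=e$ and $D^2=s$.*

The leading term $d^4/12$ cannot be lowered (5.5). For quintics we obtain the complete list of Picard lattices of rank two (5.6).

The quartic case of Theorem 1.2 goes back to Mori [Mo] and rests on the period map of K3 surfaces. For $d\ge5$, Ciliberto, Harris and Miranda [CHM] constructed infinitely many general components; see also [CL]. Determinantal components are studied in [LLV]. The equidistribution theorem of Tayou and Tholozan [TT] produces loci of large discriminant, without an explicit bound. Our proof starts from a determinantal surface with four nodes and adds the four $(-2)$-curves to its divisor class. Lagrange's four square theorem then reaches every larger discriminant.

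The modularity in Theorem 1.1 comes from the theorem of Kudla and Millson [KM], in the form given by Garcia [Ga]. Combining it with simultaneous resolution follows [MP] and Greer [Gr]. A related form, for hyperplane sections of a quintic threefold, was proposed on physical grounds in [GSY].

## 2. Periods near rational double points

**2.1.** Let $S=\mathbb C[x_0,\dots,x_3]$. Let $X=\{F=0\}$ be a surface of degree $d\ge5$ with at most rational double points, and let $Y\to X$ be its minimal resolution. Write $Z$ for the finite scheme cut out by the partials of $F$, and $I$ for its saturated ideal. Assume that $Z$ imposes independent conditions on $S_d$.

Let $\mathfrak h_p\subset H^2(Y,\mathbb C)$ be spanned by the exceptional curves over $p$. Put $\mathfrak h=\bigoplus\mathfrak h_p$, and let $\mathcal W$ be the Weyl group. A neighbourhood of $F$ in $S_d$ is a product $(\mathfrak h/\mathcal W)\times T$, where $T$ is the equisingular locus and has tangent space $I_d$. Over $\mathfrak h\times T$ the family has a simultaneous resolution [Br]. The map $\mathfrak h\to\mathfrak h/\mathcal W$ has zero differential at the origin.

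The holomorphic 2-forms are $\omega_x=\operatorname{Res}(x\Omega/F)$ with $x\in S_{d-4}$. Each $\lambda\in H^2(Y,\mathbb C)$ thus has a period map
$$P_\lambda:\mathfrak h\times T\longrightarrow S_{d-4}^\vee,\qquad P_\lambda(x)=\lambda\cdot\omega_x .$$
An integral class is algebraic exactly where its period map vanishes. Let $\mathrm{ev}_p\in S_{d-4}^\vee$ denote evaluation at $p$.

**2.2. Lemma.**

(i) *If $\lambda\in\mathfrak h$, then $P_\lambda$ vanishes on $\{0\}\times T$. For any $\lambda$, the derivative of $P_\lambda$ at the origin along $v=\sum v_p\in\mathfrak h$ is $\sum_p c_p(\lambda\cdot v_p)\,\mathrm{ev}_p$, with constants $c_p\ne0$.*

(ii) *If $\lambda\perp H,\mathfrak h$, then $P_\lambda$ descends to $S_d$. There is a linear form $\varphi_\lambda$ on $S_{2d-4}$, linear in $\lambda$, such that the derivative along $G\in S_d$ is $x\mapsto\varphi_\lambda(xG)$.*

(iii) *If moreover $X$ is nodal and $\lambda\neq0$ is of type $(1,1)$, then $\varphi_\lambda$ is nonzero on $I_{2d-4}$.*

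*Proof.* (i) The exceptional curves persist along $T$, which gives the first claim. Write $\lambda=\lambda'+\sum\lambda_p$ with $\lambda'\perp\mathfrak h$ and $\lambda_p\in\mathfrak h_p$. The map $P_{\lambda'}$ is $\mathcal W$-invariant, so its derivative along $\mathfrak h$ is zero.

The class $\lambda_p$ is a combination of vanishing cycles at $p$. In the weighted homogeneous versal family, the period of the standard 2-form over $\lambda_p$ is a nonzero constant times $\lambda_p\cdot v_p$ [Loo]. Multiplying the form by a function of positive weight raises the degree in $v_p$. So only the value $x(p)$ enters the derivative.

(ii) Represent $\lambda$ by a cycle in the smooth part of $X$. Up to a constant, $P_\lambda(x)$ is the integral of $x\Omega/F$ over the tube $\gamma$ around that cycle. Differentiating gives $\varphi_\lambda(Q)=-\int_\gamma Q\Omega/F^2$, with the same constant.

(iii) For nodal $X$, the residues of $Q\Omega/F^2$ with $Q\in I_{2d-4}$ span $H^{2,0}\oplus H^{1,1}$ of the primitive cohomology of $X$ [DSW, 2.2–2.3]. ∎

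## 3. There is a modular form

In this section and the next, $d=5$. Thus $p_g=4$ and $K_Y=H$. What is special to quintics is that a general $\mathbb P^{p_g}$ meets only rational double points. For $d\ge6$ it meets the triple points, which have codimension $7$.

**3.1. Lemma.** *Let $U\subset\mathbb P^{55}$ be the open set of quintics having only rational double points, of total Milnor number at most $4$. Its complement has codimension at least $5$.*

*Proof.* Quintic forms realize all 5-jets at a point. The jets that are singular, but not of type $A_1,\dots,A_4$ or $D_4$, have codimension $8$. Letting the point move, such singularities occur in codimension at least $5$.

Suppose next that all singular points are of these five types and that $Z$ has length at least $5$. The equisingular stratum then has tangent space inside $I_5$. A subscheme of $Z$ of length $5$ imposes independent conditions on quintics. ∎

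**3.2. The numbers $N_e(m)$.** Let $\widetilde U\to U$ be the normalization of $U$ in the finite cover on which $H^2(X,\mathbb Z/3)$ becomes constant, and let $g$ be its degree. The local monodromy group at a point of $U$ is the finite group $\mathcal W$, which injects modulo $3$. Hence $\widetilde U$ is locally the cover of 2.1. The groups $H^2(Y,\mathbb Z)$ therefore form a variation of Hodge structure on all of $\widetilde U$.

Let $B\subset U$ be a very general $\mathbb P^4$, with hyperplane class $\eta$. Its preimage $\widetilde B$ is smooth and projective. Since $\omega_x$ has degree $-1$ in $F$, the dual of the Hodge bundle is
$$\mathcal E=S_1^\vee\otimes\mathcal O(-\eta).$$

The classes $D\in H^2(Y,\mathbb Z)$ with given $e$ and $m$ form a covering space of $\widetilde B$. On it the periods $P_D$ define a section of $\mathcal E$. The zero scheme $\mathcal Z_e(m)$ is compact, because $m$ bounds the Hodge norm of the primitive part of an algebraic class. We define
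$$N_e(m)=\frac1g\,\deg\big(\text{top Chern class of }\mathcal E\text{ localized on }\mathcal Z_e(m)\big).$$
An isolated point over a smooth quintic counts with its length. For $e=0$, both $D$ and $-D$ are counted. The class $D=0$ gives $N_0(0)=\int_B(-\eta)^4=1$.

**3.3. Proposition.** *The vector $(\Theta_e)_{e\bmod5}$, where $\Theta_{-e}=\Theta_e$, is a holomorphic modular form of weight $26$ for $SL_2(\mathbb Z)$ and the Weil representation of the lattice $A_4$.*

*Proof.* Let $\Lambda$ be the lattice $H^\perp\subset H^2(Y,\mathbb Z)$ with its sign reversed. It is even, since $H$ is the canonical class, and has signature $(44,8)$. Projection identifies $H^2(Y,\mathbb Z)/\mathbb ZH$ with $\Lambda^\vee$. The class $D$ goes to a vector of half-norm $m/10$, lying in the coset $e\in\Lambda^\vee/\Lambda=\mathbb Z/5$. The discriminant form is $3e^2/5$. The map $e\mapsto2e$ identifies it with that of $A_4$.

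We use the following theorem ([KM]; [Ga, Theorem 1.2]). On an arithmetic quotient of the period domain of $\Lambda$, form the generating series of the cohomology classes of the Hodge loci, with constant term the top Chern class of the dual Hodge bundle. This series is a holomorphic modular form of weight $\frac12\operatorname{rank}\Lambda$, and its coset components transform by the Weil representation.

On the period domain each Hodge locus is the zero scheme of a regular section. Its pull-back under the period map of $\widetilde B$ is therefore the localized class of 3.2. Integrate over $\widetilde B$. ∎

## 4. Nodes, lines and conics

Seven coefficients will determine $\Theta$. Note that $m\equiv0,6,4\pmod{10}$ for $e=0,1,2$ respectively.

**4.1. Lemma.** *Let $X\in U$ and $D\in\operatorname{Pic}Y$.*

(i) *If $e=0$ and $m=10$, then $D$ is a root of some $\mathfrak h_p$.*

(ii) *If $e=1$ then $m\ge16$, and if $e=2$ then $m\ge24$. In case of equality, $h^0(D)=1$ and $h^1(D)=0$. The image of $D$ in $X$ is then a line, respectively a conic, and $h^0(H-D)$ is $2$, respectively $1$.*

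*Proof.* For $e=0,1,2$, Riemann–Roch gives
$$h^0(D)-h^1(D)+h^0(H-D)=\chi(D)=\frac{50-m}{10},\quad\frac{46-m}{10},\quad\frac{44-m}{10}.$$
Let $A$ be a general plane section. If $G-H$ is not effective, the sections of $G$ inject into those of $G|_A$. On a smooth plane quintic, a line bundle has at most one section in degree $\le3$, two in degree $4$, and three in degree $5$.

Hence $\chi(D)\le3$ for $e=1$, and $\chi(D)\le2$ for $e=2$. Equality forces the stated dimensions. Since $D$ and $H-D$ are then both effective, the image of $D$ is a plane curve. This proves (ii).

In (i) we have $\chi(D)=4$. If neither $D$ nor $-D$ were effective, the left side would be at most $3$. So $\pm D$ is supported on exceptional curves, and $D^2=-2$. ∎

In particular $N_1(6)=N_2(4)=N_2(14)=0$.

**4.2. Proposition.** $N_0(10)=-175$, $\ N_1(16)=1275$, $\ N_2(24)=-187850$.

*Proof.* Suppose that $\mathcal Z=\mathcal Z_e(m)$ is smooth of codimension $c$. The derivative of the section embeds its normal bundle $\mathcal N$ in $\mathcal E$, and the localized class is $c_{4-c}(\mathcal E/\mathcal N)$ [Fu, 6.3].

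*Nodes.* The period of a root $D\in\mathfrak h_p$ vanishes on its reflecting hyperplane, and has nonzero derivative by 2.2(i). So $\mathcal Z$ is smooth of codimension one, and $\mathcal N$ is spanned by $\mathrm{ev}_p$. Thus $\mathcal N=\mathcal O(-\eta-h)$, where $h$ is the hyperplane class of $\mathbb P^3\ni p$.

Over a one-nodal quintic there are $g/2$ points of $\widetilde B$, each with two roots. So $\mathcal Z$ maps with degree $g$ onto the variety of pairs $(F,p)$ with $F$ singular at $p$. Hence
$$N_0(10)=\int_{B\times\mathbb P^3}(\eta+4h)^4\,\frac{(1-\eta)^4}{1-\eta-h}=1-16+96-256=-175 .$$

*Lines and conics: the scheme structure.* Put $c=2$ for lines and $c=3$ for conics. Let $\mathcal F$ be the variety of pairs $(F,\Gamma)$, with $\Gamma$ a line or conic on $\{F=0\}$. It has dimension $55-c$. We claim that $\mathcal Z$ is smooth of codimension $c$.

Write $F=u_1F_1+u_2F_2$, where $u_1,u_2$ are the equations of $\Gamma$. At smooth points of $\Gamma$, the scheme $\Gamma\cap Z$ is cut out by $F_1$ and $F_2$. Each point of $\Gamma\cap Z$ costs one condition on $\mathcal F$, and a nonreduced point costs three. Line pairs cost one condition and double lines three. Over $B$, therefore, $\Gamma$ is reduced, and $\Gamma\cap Z$ consists of $\rho\le2$ reduced points at which $\Gamma$ is smooth.

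We work on $\mathfrak h\times T$ at such a point. The deformations of the divisor $D$ in this family have dimension at least that of the base plus $\chi(\mathcal O_D(D))=-c$ [Ko, I.2.15]. As $h^0(D)=1$, the zero scheme of $P_D$ has codimension at most $c$. It remains to bound its tangent space.

Let $(v,G)\in\mathfrak h\oplus I_5$ be tangent to it. We have $h^1(H-D)=h^1(D)=0$. The restriction $H^0(D)\to H^0(D|_A)$ is onto, so $h^1(2H-D)=h^1(D-H)=0$ as well. By Riemann–Roch, the sections of $H-D$ and $2H-D$ give all linear and quadratic equations of $\Gamma$.

These sections and that of $D$ all extend to the first order deformation $(v,G)$. We obtain a deformation of $\Gamma$ which lies on $\{F+\varepsilon G=0\}$ at the generic points of $\Gamma$. Since $\Gamma$ is reduced, it does so everywhere. Thus $G$ lies in the subspace $L\subset S_5$ given by the image of the tangent space of $\mathcal F$.

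The subspace $L$ has codimension at least $c$ and contains $I_\Gamma(5)$. The ideal of $\Gamma$ is generated in degree $\le2$, and cubics surject onto $\mathcal O_Z$. So $L+I_5$ has codimension at most $\rho$. It follows that $L\cap I_5$ has codimension at least $c-\rho$ in $I_5$.

On the other hand, a smooth curve through a singular point $p$ is not Cartier there. So $D\not\perp\mathfrak h_p$ at each of the $\rho$ points. By 2.2(i), the derivative of $P_D$ has rank at least $\rho$ on $\mathfrak h$. Altogether the tangent space has codimension at least $c$. The claim follows by Bertini's theorem, since $B$ is general.

The map from $\mathcal Z$ to the part $\mathcal F_B$ of $\mathcal F$ over $B$ is finite of degree $g$. The smooth quintics are dense in both. At those points, the 2-forms vanishing on $\Gamma$ annihilate $\mathcal N$. By continuity and a comparison of ranks,
$$\mathcal E/\mathcal N=I_\Gamma(1)^\vee\otimes\mathcal O(-\eta)\quad\text{on all of }\mathcal Z .$$

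*Lines.* Let $\mathcal S$ and $\mathcal Q$ be the tautological bundles on the Grassmannian of lines. Put $\sigma=c_1(\mathcal S^\vee)$ and $\tau=c_2(\mathcal S^\vee)$, so that $\sigma^4=2$ and $\sigma^2\tau=\tau^2=1$. The Chern classes of $\operatorname{Sym}^5\mathcal S^\vee$ are
$$c_2=85\sigma^2+35\tau,\qquad c_3=225\sigma^3+350\sigma\tau,\qquad c_4=274\sigma^4+1183\sigma^2\tau+259\tau^2 .$$
The class of $\mathcal F_B$ is $c_6(\operatorname{Sym}^5\mathcal S^\vee(\eta))$, and $\mathcal E/\mathcal N=\mathcal Q(-\eta)$. Therefore
$$N_1(16)=\int c_2\cdot(\sigma^2-\tau)-c_3\cdot\sigma+c_4=85-800+1990=1275 .$$

*Conics.* Let $y$ be the hyperplane class on the space $\check{\mathbb P}^3$ of planes. Then $N_2(24)=\int_{\mathcal F}\eta^{51}(y-\eta)$.

On the plane of $\Gamma$, the form $F$ factors as a conic times a cubic. Let $z$ and $w$ be the tautological classes of the $\mathbb P^5$-bundle of conics and the $\mathbb P^9$-bundle of cubics over $\check{\mathbb P}^3$. Then $\mathcal F$ is birational to a projective bundle over their fibre product. It is the projectivization of an extension of $\mathcal O(-z-w)$ by $S_4\otimes\mathcal O(-y)$, whose Segre class is $(1-y)^{-35}(1-z-w)^{-1}$.

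The bundles of conics and cubics have Segre classes $(1-y)^4$ and $(1-y)^{10}$. So $(1-z-w)^{-1}$ pushes forward to $\sum t_ny^n$, where
$$t_n=(-1)^n\sum_{i+k=n}\binom{14+n}{5+i}\binom4i\binom{10}k .$$
This gives $(t_0,\dots,t_3)=(2002,\,-50050,\,585520,\,-4234360)$. Hence
$$N_2(24)=-\int_{\check{\mathbb P}^3}(1-y)^{-34}\sum t_ny^n=-187850 .\qquad∎$$

## 5. Which lattices occur

We now prove Theorem 1.2, so $d\ge5$ is arbitrary. After replacing $D$ by $\pm D+tH$, we may assume that $e=d(d-3)/2+r$ with $0\le r\le d/2$.

**5.1. A determinantal surface.** Put $a=r+1$ and $b=d-2-r$. Both are positive. Consider square matrices
$$M:\ \mathcal O(-1)^{(a-b)_+}\oplus\mathcal O(-2)^{b-1}\oplus\mathcal O(-3)\longrightarrow\mathcal O^{a}\oplus\mathcal O(-1)^{(b-a)_+},$$
where $t_+=\max(t,0)$. They have size at least $2$, their entries have degrees $1$, $2$ or $3$, and $\det M$ has degree $d$.

Fix all columns but the last in a general way. Their maximal minors generate the ideal of a smooth irreducible curve $C$ [PS, Theorem 6.2]. As the last column varies, $\det M$ runs through $I_C(d)$. One of the minors, say $G_0$, has degree $d-3$. It is irreducible, being of least degree in $I_C$.

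On $X=\{\det M=0\}$, the cokernel of $M$ is $\mathcal O(D_0)$ with $D_0=(d-3)H-C$. The presentation gives $\chi(D_0)=r+1$ and $\chi(D_0-H)=1$. By Riemann–Roch, $D_0\cdot H=e$ and $D_0^2=(d-4)e+2r-2p_g$. So $D_0$ has discriminant
$$\frac{d^2(d^2-1)}{12}-2d-r(d-r)>0 .$$
The hypothesis of Theorem 1.2 and admissibility now say that $s=D_0^2-2j$ for some integer $j\ge0$.

Choose general coordinates. The vertices $p_0,\dots,p_3$ of the coordinate tetrahedron then lie off $\{G_0=0\}$, and its edges miss $C$. Let $\mathcal L\subset I_C(d)$ consist of the forms singular at the four vertices.

**5.2. Lemma.** *A general $F\in\mathcal L$ has nodes at $p_0,\dots,p_3$ and no other singular points. If $\delta_0,\dots,\delta_3$ are the exceptional curves, then $H,C,\delta_0,\dots,\delta_3$ are a basis of a saturated sublattice of $H^2(Y,\mathbb Z)$.*

*Proof.* Cubics realize arbitrary 1-jets at the four vertices, so
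$$I_C(d)=\mathcal L+G_0S_3 .\tag{5.1}$$
Let $\mathcal C$ be spanned by the four squarefree cubic monomials. Then $G_0\mathcal C\subset\mathcal L$. A general member of $\mathcal C$ has nodes at the vertices, and hence so does $F$.

The base locus of $\mathcal C$ is the union of the edges. By (5.1), the base points of $\mathcal L$ on $\{G_0=0\}$ are the points of $C$. So all base points lie on $C$ or on the edges.

Along $C$, (5.1) shows that $\mathcal L$ generates the ideal of $C$. At a point of an edge that is not a vertex and has $G_0\neq0$, the system $G_0\mathcal C$ generates the ideal of the edge. In both cases a singularity at the point imposes at least two conditions on $\mathcal L$. The base locus has dimension one, so Bertini's theorem gives the first claim.

For the second, let $\Pi$ be a general plane. Let $V\subset\mathbb P^3$ be the complement of $\Pi$ and of the five surfaces $\{x_i=0\}$, $\{G_0=0\}$. The system $\mathcal C$ is the Cremona transformation, so $\mathcal L$ embeds $V$. The Lefschetz theorem for smooth quasi-projective varieties [GM, II.5.1] gives $H_1(X\cap V,\mathbb Z)\cong H_1(V,\mathbb Z)$. This group is generated by meridians of the five surfaces.

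On each of the five surfaces, $\mathcal L$ cuts a linear system of positive dimension. So each of them meets $X$ transversally at some point of
$$Y^\circ=Y\setminus(\Pi\cup C\cup\delta_0\cup\dots\cup\delta_3).$$
Every meridian thus bounds a disc in $Y^\circ$. As $H_1(X\cap V)$ surjects onto $H_1(Y^\circ)$, we get $H_1(Y^\circ,\mathbb Z)=0$. By the exact sequence of the pair $(Y,Y^\circ)$, intersection with the six removed curves maps $H_2(Y,\mathbb Z)$ onto $\mathbb Z^6$. This is the second claim. ∎

Fix such an $F=\det M$ and use the notation of 2.1. Let $\lambda$ be the projection of $D_0$ orthogonal to $H$. It is nonzero and orthogonal to $\mathfrak h$.

**5.3. Lemma.** *The restriction of $P_\lambda$ to $T$ is a submersion at $F$. Let $T_\lambda\subset T$ be its zero locus. A class $\nu\perp H,\mathfrak h$ that stays of type $(1,1)$ along $T_\lambda$ is a multiple of $\lambda$.*

*Proof.* Let $\mathfrak c$ be the ideal of submaximal minors of $M$. It contains $G_0$, and its generators have degrees between $d-3$ and $d-1$. It has no zeros in $\mathbb P^3$: off $C$ the fixed columns are independent, and along $C$ the surface is smooth. By Gulliksen and Negård [GN], $S/\mathfrak c$ is then an Artinian Gorenstein ring with socle in degree $2d-4$.

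The differential of the determinant at $M$ has image $\mathfrak c_d$. The curve $C$ deforms with the matrix, so $P_\lambda$ vanishes on all nearby determinants. Hence $\varphi_\lambda$ kills $\mathfrak c_dS_{d-4}=\mathfrak c_{2d-4}$. It is nonzero by 2.2(iii).

Since $\mathfrak c_{d-4}=0$, Gorenstein duality shows that $dP_\lambda:S_d\to S_{d-4}^\vee$ is onto, with kernel $\mathfrak c_d$. Since $G_0S_3\subset\mathfrak c_d$ surjects onto $\mathcal O_Z$, we have $S_d=\mathfrak c_d+I_d$. So $dP_\lambda$ is onto on $I_d$ too, and $T_\lambda$ has tangent space $\mathfrak c_d\cap I_d$.

It follows that $\varphi_\nu$ kills $R=(\mathfrak c_d\cap I_d)S_{d-4}$. From $\mathfrak c_d=(\mathfrak c_d\cap I_d)+G_0S_3$ we get $\mathfrak c_{2d-4}=R+G_0S_{d-1}$. Moreover $R\subset I$, and $R$ contains $G_0I_3S_{d-4}=G_0I_{d-1}$. Therefore $R=\mathfrak c_{2d-4}\cap I_{2d-4}$, which is the kernel of $\varphi_\lambda$ on $I_{2d-4}$.

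So $\varphi_{\nu-c\lambda}$ vanishes on $I_{2d-4}$ for some constant $c$. By 2.2(iii), $\nu=c\lambda$. ∎

**5.4. Proof of Theorem 1.2.** By Lagrange's theorem, write $j=n_0^2+\dots+n_3^2$. Put
$$D=D_0+\sum n_i\delta_i\in H^2(Y,\mathbb Z).$$
Then $D\cdot H=e$ and $D^2=s$.

On $\{0\}\times T$ we have $P_D=P_\lambda$, by 2.2(i). By 5.3, the zero scheme $\Sigma$ of $P_D$ is smooth of codimension $p_g$ near the origin. It maps submersively onto $\mathfrak h$, with fibre $T_\lambda$ over $0$. A general point of $\Sigma$ thus lies off the reflecting hyperplanes. There the surface is smooth and the map $\mathfrak h\times T\to S_d$ is étale. We have found a reduced branch of codimension $p_g$ along which $D$ is algebraic.

The Picard group at a very general point of $\Sigma$ consists of the integral classes $\xi$ with $P_\xi=0$ on all of $\Sigma$. Restrict to $T_\lambda$ and apply 5.3 to the projection of $\xi$ orthogonal to $H$ and $\mathfrak h$. This gives
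$$\xi=cD+c'H+\sum y_i\delta_i$$
with rational coefficients. So the period map of $\sum y_i\delta_i$ vanishes on $\Sigma$. The tangent space of $\Sigma$ surjects onto $\mathfrak h$, so 2.2(i) forces all $y_i=0$.

By 5.2, $\mathbb ZH\oplus\mathbb ZD$ is saturated. Hence it is the whole Picard group. In particular no larger Noether–Lefschetz locus contains the branch, which therefore spans a component of $NL_d$. ∎

**5.5. Remark.** The constant $1/12$ is optimal. Let a class $D\notin\mathbb ZH$ stay algebraic along a general component $\Sigma$. We claim that
$$m\ge d(d^3-6d^2+14d-24)/12 .$$
By Riemann–Roch, every twist $L=\pm D+tH$ has $\chi(L)\ge(d^3-4d)/24-m/2d$. So it suffices to find a twist with $\chi(L)\le d(d-3)/4+1$. We may assume that all twists have $\chi>0$.

Work on a very general member of $\Sigma$. If $L$ is effective, the bound [Ko, I.2.15] gives $\operatorname{codim}\Sigma\le p_g-\chi(L)+h^0(L)$. Hence $\chi(L)\le h^0(L)$.

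Let $L$ and $L'$ be the lowest effective twists of $D$ and $-D$. Since $\chi(L-H)>0$, the class $K+H-L$ is effective. So the degrees of $L$ and $L'$ add up to at most $d(d-3)$, and one of them has degree at most $d(d-3)/2$. Its sections inject into those on a plane section, and Clifford's theorem gives the required bound.

**5.6. Corollary.** *An admissible pair $(e,s)$ gives the Picard lattice $\mathbb ZH\oplus\mathbb ZD$ of a smooth quintic if and only if $m=16$, $m=24$ or $m\ge34$.*

*Proof.* Theorem 1.2 covers all admissible $m\ge34$. Lines and conics give $16$ and $24$, by [Lo, Corollary II.3.8].

Suppose now that $0<m\le30$ and $e\in\{0,1,2\}$. Then $\chi(D)\ge2$. If $e=2$, Lemma 4.1 gives $m=24$. If $e\le1$ and $D$ is not a line, then $h^0(H-D)\ge2$.

In that case a moving integral component of $|H-D|$ has degree $f\le5$, and adjunction gives $2p_a-2\ge f$. By Castelnuovo's bound it is a plane curve of degree $4$ or $5$. Degree $5$ would give $D=0$, so it is residual to a line $\ell$. Then $\ell-D$ is effective, so $D=\ell-\ell'$ for a second line $\ell'$. But $H,\ell,\ell'$ are independent, and the Picard number is at least three. ∎

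## 6. The formula

**6.1. Proof of Theorem 1.1.** Let $E_2,E_4,E_6$ be the Eisenstein series with constant term $1$, and let $\Delta=q-24q^2+\cdots$ be the cusp form of weight $12$. Write $f'=q\,df/dq$.

Let $\theta_e$ be the theta series of the coset $2e$ of $A_4$ in its dual. Serre derivatives give forms of weights $4$ and $6$ for the same representation:
$$\alpha=E_2\theta-6\theta',\qquad\beta=\tfrac5{18}\,(E_4\theta-E_2\alpha+3\alpha').$$
Their expansions begin as follows.

| | $e=0$ | $e=1$, divided by $q^{3/5}$ | $e=2$, divided by $q^{2/5}$ |
|---|---|---|---|
| $\theta$ | $1+20q+30q^2$ | $10+25q+60q^2$ | $5+30q+30q^2$ |
| $\alpha$ | $1-124q-882q^2$ | $-26-455q-2196q^2$ | $-7-342q-1482q^2$ |
| $\beta$ | $10q-90q^2$ | $-3+20q-18q^2$ | $1-9q+36q^2$ |

The determinant of this $3\times3$ matrix of forms has weight $12$ and leading term $-72q$. Its character is trivial on the translation $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, hence trivial. So the determinant is $-72\Delta$. By 3.3 and Cramer's rule,
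$$72\,\Theta=f_{24}\,\theta+f_{22}\,\alpha+f_{20}\,\beta ,$$
with scalar modular forms $f_k$ of weight $k$. These lie in spaces of dimensions $3$, $2$ and $2$.

The values $N_0(0)=1$ and $N_1(6)=N_2(4)=0$ give the constant terms $47$, $25$, $-60$. The values $N_0(10)=-175$, $N_1(16)=1275$ and $N_2(14)=0$ give the coefficients $-4715$, $-5125$, $-5700$ of $q$.

This determines $f_{22}$ and $f_{20}$, whose coefficients of $q^2$ are $1103400$ and $-4975200$. Finally, $N_2(24)=-187850$ shows that the coefficient of $q^2$ in $f_{24}$ is $-490200$. We obtain
$$\boxed{\begin{aligned}72\,\Theta={}&\big(47E_4^6-72395\,E_4^3\Delta+8679600\,\Delta^2\big)\,\theta\\&+\big(25E_4^4E_6-16525\,E_4E_6\Delta\big)\,\alpha\\&+\big(-60E_4^5+66300\,E_4^2\Delta\big)\,\beta .\end{aligned}}\tag{6.1}$$
Expanding gives the series in 1.1. ∎

**6.2. Remarks.** The following two checks are not used in the proofs, and we only record their outcome.

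(1) The classes of discriminant $26$ given by a line and a node off it form a curve over $B$. A direct excess intersection computation on that curve gives $-230775$. This is the value of $N_1(26)$ in (6.1).

(2) Elliptic quartics have $m=36$. Two singular configurations have the same invariants.

The first is a line with two nodes off it. On the surface $\mathcal F_B$ of pairs $(F,\text{line})$ we have $\eta^2=1990$, $\eta\sigma=800$, $\sigma^2=205$, and the canonical class is $\eta+11\sigma$. The pairs with a node off the line form a curve of class $240\eta-24\sigma$. This curve has $2463405$ cusps, and its normalization has canonical degree $6177070$. So it has $48469240$ double points, which count the configuration.

The second is a line through a node, with class $\ell-\delta$. It contributes an excess term of $50580$. Subtracting both from $N_1(36)$ leaves
$$873187750-48469240-50580=\mathbf{824667930}.$$
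This is exactly the value at $d=5$ of the polynomial of degree $32$ obtained in [CLV] by Bott's formula.
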